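\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\n}{\mathfrak n}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\title[The linear AFL for arbitrary quadratic extensions]{The linear Arithmetic Fundamental Lemma of $\GL_{2h}$ for arbitrary quadratic extensions}
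\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K_1,K_2$ be separable quadratic extensions of a non-Archimedean local field. We identify the intersection number of their CM cycles on the Lubin--Tate space of height $2h$ with the derivative of an explicit orbital integral, for every $h$ and every spherical Hecke function. There is no condition on ramification or on the characteristic. When both extensions are ramified, the orbital integral counts lattices over a non-maximal order, weighted by a genus character.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
The linear Arithmetic Fundamental Lemma (linear AFL) compares intersection numbers on a Lubin--Tate space with derivatives of orbital integrals on $\GL_{2h}$. It is a local input to a generalization of the Gross--Zagier formula proposed by W.~Zhang; see \cite{Li22}. For two cycles attached to one unramified quadratic extension, Li proved it for $h=1$ in \cite{Li22}, and for $h=2$ with the unit Hecke function in \cite{Li19}. Howard and Li \cite{HL} extended the conjecture to two extensions of which at least one is unramified, and proved it for $h=1$. The case $h=2$ with the unit function is in \cite{Li25}. Li and Mihatsch \cite{LM} studied the reduction of a non-basic version to the basic one.

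If both extensions are ramified, the intersection number is still defined, but the usual orbital integrals of spherical functions vanish identically. The conjectures above therefore exclude this case. In this paper we give a definition of the analytic side which covers it, and we prove the resulting identity in all cases.

\subsection{Double structures}
Let $F$ be a non-Archimedean local field with integers $\OO$, uniformizer $\pi$, valuation $v$ and residue field $\mathbb F_q$. Let $K_1,K_2$ be separable quadratic field extensions of $F$, possibly equal, with rings of integers $R_i=\OO[\zeta_i]$. A bar denotes conjugation, and $\eta$ is the quadratic character of $K_1/F$. Put
$$\zeta_0=(1,0)\in F\times F,\qquad \zeta_3=\zeta_1\otimes\zeta_2+\bar\zeta_1\otimes\bar\zeta_2\in K_1\otimes_FK_2,$$
and $K_i=F[\zeta_i]$, $R_i=\OO[\zeta_i]$ for $i=0,3$. The elements $\delta_i=\zeta_i-\bar\zeta_i$ satisfy
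\begin{equation}\label{disc}
\delta_0^2\delta_3^2=\delta_1^2\delta_2^2 .
\end{equation}
The order $R_3$ is maximal unless both $K_1$ and $K_2$ are ramified. Let $\Delta(T)=(T-\zeta_3)(T-\bar\zeta_3)$.

Throughout, $(i,j)$ is $(1,2)$ or $(0,3)$. A \emph{double structure of type $(i,j)$} in a central simple algebra of degree $2h$ is a pair $\alpha=(\alpha_i,\alpha_j)$ of embeddings of $K_i$ and $K_j$, each making the algebra a free module. The reduced characteristic polynomial of
$$w=\alpha_i(\zeta_i)\alpha_j(\zeta_j)+\alpha_j(\bar\zeta_j)\alpha_i(\bar\zeta_i)$$
is the square of a monic polynomial $P_\alpha\in F[T]$, the \emph{invariant polynomial}. We call $P_\alpha$ and $\alpha$ \emph{regular} if $P_\alpha$ is separable and prime to $\Delta$.

\subsection{The two sides}
Let $G=\GL_{2h}(F)$, with $\vol\GL_{2h}(\OO)=1$, and let $f$ be a spherical Hecke function on $G$. We also view $f$ as a function of two lattices, by $f(g\OO^{2h},g'\OO^{2h})=f(g^{-1}g')$. Let $\epsilon_G$, $\epsilon_i$ and $\epsilon$ be the proportions of invertible matrices in $\Mat_{2h}(\OO)$, $\Mat_h(R_i)$ and $\Mat_h(\OO)$.

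Let $\mathcal G$ be a one-dimensional formal $\OO$-module of height $2h$ over $\overline{\mathbb F}_q$. Let $\gamma$ be a regular double structure of type $(1,2)$ in $D=\End(\mathcal G)\otimes F$. Choose embeddings $\iota_i:R_i\to\Mat_{2h}(\OO)$ for $i=1,2$, and let $P_g$ be the invariant polynomial of $(\iota_1,g\iota_2g^{-1})$. The arithmetic-geometric side is
\begin{equation}\label{int}
\Int(P_\gamma,f)=\frac{\epsilon_G}{\epsilon_1\epsilon_2}\int_Gf(g)\,|\Res(P_\gamma,P_g)|^{-1}dg .
\end{equation}
Let $Z(\gamma_i)$ be the locus in the Lubin--Tate space of $\mathcal G$ where the action of $R_i$ deforms. By \cite[Theorem A]{HL}, which extends the formula of \cite{Li22},
$$\Int(P_\gamma,\one_{\GL_{2h}(\OO)})=\mathrm{length}\big(Z(\gamma_1)\cap Z(\gamma_2)\big).$$
(The invariant polynomial in \cite{HL} is that of $(w-\bar\zeta_3)/\delta_3$, which accounts for the discriminant factor there.) For the interpretation of other $f$ by Hecke correspondences, see \cite{Li22}.

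Now consider a regular double structure in $\End(V)$, where $\dim_FV=2h$. Let $\LL_i$ be the set of lattices in $V$ which are \emph{free} $R_i$-modules. The algebra $L=F[w]$ is a product of fields. Let $\Gamma\subset L^\times$ be the product of the groups $\pi^\ZZ$ in these fields. For $\beta$ of type $(1,2)$ put
$$\Orb_\beta(f)=\sum_{\Gamma\backslash(\LL_1\times\LL_2)}f(\Lambda_1,\Lambda_2).$$
For $\tau$ of type $(0,3)$, let $V^+$ and $V^-$ be the image and the kernel of $\zeta_0$. Each $\Lambda_0\in\LL_0$ splits as $\Lambda_0^+\oplus\Lambda_0^-$. Each $\Lambda_3\in\LL_3$ can be written as $k(R_3M)$, where $M$ is a lattice in $V^+$ and $k$ is $K_3$-linear. Its \emph{genus character} is $\chi(\Lambda_3)=\eta(\det k)$; here and below, determinants are taken over $F$. It is well defined by Lemma \ref{cond}. The analytic side is
\begin{equation}\label{orb}
\Orb_\tau(f,s)=\sum_{\Gamma\backslash(\LL_0\times\LL_3)}f(\Lambda_0,\Lambda_3)\,\chi(\Lambda_3)\left(\frac{\vol\Lambda_0^+}{\vol\Lambda_0^-}\right)^s .
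\end{equation}
Both sums are finite, since regular orbits are closed. The measures on $V^\pm$ affect \eqref{orb} only by a factor $c^s$, which plays no role in our statements.

\subsection{Main results of the paper}
\begin{thm}\label{afl}
Let $F$, $K_1$, $K_2$ and $h$ be arbitrary. Let $\gamma$ be a regular double structure of type $(1,2)$ in $D$, and let $\tau$ be one of type $(0,3)$ in $\End(V)$ with $P_\tau=P_\gamma$. For every spherical Hecke function $f$ we have $\Orb_\tau(f,0)=0$ and
\begin{equation}\label{main}
\frac1{h\ln q}\left.\frac{d}{ds}\right|_{s=0}\Orb_\tau(f,s)=\Int(P_\gamma,f).
\end{equation}
\end{thm}

If $R_3$ is maximal, \eqref{orb} is the orbital integral of \cite{HL,LM} up to the measure on $L^\times$. The main theorem of \cite{Li19} is the case where $h=2$, $f$ is the unit, and $K_1=K_2$ is unramified. The normalization there differs by a doubling of $s$ and by the measure on $L^\times$.

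If $K_1=K_2$ has discriminant $\pi^c$, then $R_3=\{(a,b)\in\OO^2:a\equiv b\bmod\pi^c\}$. In this case \eqref{orb} is a multiple of the Guo--Jacquet orbital integral of the non-spherical function
$$g\longmapsto f\left(g\mm101{\pi^c}\right).$$
Thus \eqref{main} is an arithmetic transfer identity with an explicit test function and no correction term, even for wild ramification. Its proof uses the corresponding fundamental lemma.

\begin{thm}\label{fl}
Suppose that $F$ has characteristic $0$. Let $\tau$ be regular of type $(0,3)$ and let $f$ be spherical. If there is a $\beta$ of type $(1,2)$ in $\End(V)$ with $P_\beta=P_\tau$, then $\Orb_\tau(f,0)=\Orb_\beta(f)$. Otherwise $\Orb_\tau(f,0)=0$.
\end{thm}

Our choice of $R_3$ and $\chi$ is modelled on the genus characters of Gross, Kohnen and Zagier \cite{GKZ}. Sections \ref{s2} and \ref{s3} set up coordinates and measures. Section \ref{s4} proves Theorem \ref{fl} for split $P_\tau$, by extending the parabolic reduction of \cite{Guo96,LM}. Section \ref{s5} deduces the general case from the split case and from Guo's fundamental lemma. This is a global argument in the tradition of Clozel \cite{Cl}, and it uses the simple relative trace formula of Feigon, Martin and Whitehouse \cite{FMW}.

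Theorem \ref{fl} moves the integral \eqref{int} to the analytic side. In Section \ref{s6} we write $|\Res|^{-1}$ there as the volume of a lattice, which turns the integral into a lattice count. This proves \eqref{main} for almost all orbits in characteristic $0$. Section \ref{s7} removes these two restrictions.

\section{Double structures and lattices}\label{s2}
In this section we collect the linear algebra used later.

\subsection{Classification}
We recall some facts from \cite[\S2]{HL}, valid over any field. The element $w$ commutes with both embeddings. The commutator $z=[\alpha_i(\zeta_i),\alpha_j(\zeta_j)]$ is conjugate-linear for both, and $z^2=\Delta(w)$. A regular double structure has centralizer $L=F[T]/(P_\alpha)$, and it is determined up to conjugacy by $P_\alpha$. It generates the quaternion algebra $(K_i\otimes L/L,\Delta(w))$, and conversely every embedding of this algebra gives a double structure with that invariant.

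For regular $P$ put $\sgn P=\eta(\Res(P,\Delta))$. It follows that $P$ occurs for type $(1,2)$ in $\End(V)$ exactly when all its irreducible factors have sign $1$. It also follows that $P_\gamma$ is irreducible of sign $-1$. The coefficients of $P_\gamma$ are integral, because $w\in\OO_D$.

Over a splitting field, both types become pairs of idempotents $(e,geg^{-1})$. In both cases $w=\bar\zeta_3+\delta_3w_e$, where $w_e$ is formed from the idempotents. Take $e=\mathrm{diag}(1_h,0_h)$ and write $g$ in blocks $A,B,C,E$. Then $w_e$ acts on the image of $e$ by $A(A-BE^{-1}C)^{-1}$. So the invariant polynomial $P$ of the idempotents satisfies
\begin{equation}\label{block}
\det(g)P(T)=\det\mm{(T-1)A}{TB}CE .
\end{equation}

\subsection{Lattices in $K_3^h$}
\begin{lem}\label{cond}
The character $\eta\circ\Nm$ of $K_3^\times$ is trivial on the units of an order $R$ if and only if $R\subset R_3$.
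\end{lem}
\begin{proof}
Write $R_3=\OO+\pi^c\OO_{K_3}$, and let $\mathfrak f$ be the conductor of $\eta\circ\Nm$. This character induces to the sum of the quadratic characters of $K_1$ and $K_2$. The conductor-discriminant formula and \eqref{disc} give $\Nm\mathfrak f=(\pi^{2c})$. Since $\mathfrak f$ is stable under conjugation, $\mathfrak f=\pi^c\OO_{K_3}$. The lemma follows because the character is trivial on $F^\times$.
\end{proof}

Let $V=K_3^h$ and $H_3=\GL_h(K_3)$. A function $\phi$ on the lattices in $V$ is \emph{equivariant} if $\phi(k\Lambda)=\eta(\det k)\phi(\Lambda)$ for $k\in H_3$. An example is $\chi$, extended by zero, where we take $V^+=F^h$. Put
$$(f\phi)(\Lambda)=\sum_{\Lambda'}f(\Lambda,\Lambda')\phi(\Lambda'),\qquad f^\vee(\Lambda,\Lambda')=f(\Lambda',\Lambda).$$

\begin{lem}\label{bass}
\textup{(a)} An $R_3$-stable lattice which is not free is fixed by some $k\in H_3$ with $\eta(\det k)=-1$.

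\textup{(b)} Let $\phi$ be equivariant or $H_3$-invariant. Then $\phi(\bar\Lambda)=\phi(\Lambda)$ and $f\phi=f^\vee\phi$. Here $f$ need not have compact support, provided the sums converge absolutely or have non-negative terms.
\end{lem}
\begin{proof}
Quadratic orders are Bass rings, so every lattice has the form $k(R^{(1)}\oplus\dots\oplus R^{(h)})$, with $k\in H_3$ and orders $R^{(a)}\subset K_3$ \cite[\S7]{Ba}. Part (a) now follows from Lemma \ref{cond}. Also $\bar\Lambda=\bar kk^{-1}\Lambda$, which gives the first claim of (b).

For the second we use Gelfand's trick. Let $\Lambda^*$ be the dual lattice for the form $\tr_{K_3/F}({}^txy/\delta_3)$. The dual of an order is an $F^\times$-multiple of that order. Hence $\Lambda^*=k'\Lambda$ with $\det k'$ a square, and $\phi(\Lambda^*)=\phi(\Lambda)$. The same applies to $f\phi$. We conclude from $f(\Lambda^*,\Lambda'^*)=f(\Lambda',\Lambda)$.
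\end{proof}

\subsection{Coordinates}
For lattices $M,N\subset F^h$ and $t\in\Mat_h(F)$, put
$$\Lambda(M,N,t)=M+(t-\zeta_3)N\subset V,\qquad \phi(M,N,t)=\phi(\Lambda(M,N,t)).$$
Every lattice has this form, and
\begin{equation}\label{incl}
\Lambda(M,N,t)\subset\Lambda(M',N',t')\iff M\subset M',\ \ N\subset N',\ \ (t-t')N\subset M'.
\end{equation}
An element $x\in\GL_h(F)\subset H_3$ sends $\Lambda(M,N,t)$ to $\Lambda(xM,xN,xtx^{-1})$. Equivariant functions are invariant under such $x$.

Let $\tau_t$ be the double structure with $V^+=F^h$ and $V^-=(t-\zeta_3)F^h$. In this decomposition
\begin{equation}\label{mat}
\zeta_3=\mm t{\Delta(t)}{-1}{\zeta_3+\bar\zeta_3-t},\qquad w=\mm t00t .
\end{equation}
So the invariant polynomial of $\tau_t$ is the characteristic polynomial $P_t$ of $t$. Every regular $\tau$ is conjugate to some $\tau_t$. With $\vol\OO^h=1$ we have
\begin{equation}\label{orbt}
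\Orb_{\tau_t}(f,s)=\sum_{\Gamma\backslash\{(M,N)\}}(f\chi)(M,N,t)\left(\frac{\vol M}{\vol N}\right)^s .
\end{equation}
If $r\ge0$ and $\pi^r\zeta_3$ preserves $\Lambda(M,N,t)$, then \eqref{mat} gives
\begin{equation}\label{bound}
\pi^rtM\subset M,\qquad \pi^rtN\subset N,\qquad \pi^rM\subset N,\qquad \pi^r\Delta(t)N\subset M .
\end{equation}
Finally, $(t-\zeta_3)\overline{\Lambda(M,N,t)}=\Lambda(\Delta(t)N,M,t)$. For equivariant $\phi$ and regular $P_t$, Lemma \ref{bass} therefore gives
\begin{equation}\label{swap}
\phi(\Delta(t)N,M,t)=\sgn(P_t)\,\phi(M,N,t).
\end{equation}
In particular $\Orb_\tau(f,0)=0$ if $\sgn P_\tau=-1$. This is the first assertion of Theorem \ref{afl}.

\section{Integration in homogeneous spaces}\label{s3}
From here to the end of Section \ref{s6}, $F$ has characteristic $0$. In this section we compare the measures on the two sides.

For $i=1,2,3$, identify $R_i^h$ with $\OO^{2h}$ by using the basis $1,\zeta_i$ in each coordinate. Let $\iota_i$ be the resulting embeddings, and let $\iota_0$ be given by $V^+=F^h$ and $V^-=\zeta_3F^h$. All four are block diagonal with blocks of size $2$. Their centralizers $H_i\subset G$ carry the measures with $\vol\GL_h(R_i)=1$.

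For either type, $P_g$ denotes the invariant polynomial of $(\iota_i,g\iota_jg^{-1})$. For type $(0,3)$ put $\Omega(g)=\eta(\det k)$, where $k\in H_3$ agrees with $g^{-1}$ on $V^+$. This is the genus character of $g\OO^{2h}$. For type $(1,2)$ put $\Omega=1$. For a function $f$ on $G$ and regular $P=P_g$, let
$$O_{ij}(P,f)=\int_{\Gamma\backslash(H_i\times H_j)}(f\Omega)(k_i^{-1}gk_j)\,dk_i\,dk_j ,$$
and let $O_{ij}(P,f)=0$ if there is no such $g$. For spherical $f$ these integrals are $\Orb_\beta(f)$ and $\Orb_\tau(f,0)$.

\begin{prop}\label{weyl}
There is a measure $\mu$ on the regular polynomials, with positive locally constant density and independent of the type, such that
$$\frac{\epsilon_G}{\epsilon_i\epsilon_j}\int_G(f\Omega)(g)\,dg=\int O_{ij}(P,f)\,d\mu(P).$$
For $f\in C_c^\infty(G)$ the function $O_{ij}(\cdot,f)$ is locally constant.
\end{prop}
\begin{proof}
Let $\omega_G$ and $\omega_i$ be the invariant volume forms given by the lattices $\Mat_{2h}(\OO)$ and $\Mat_h(R_i)$. They give $\GL_{2h}(\OO)$ and $\GL_h(R_i)$ the volumes $\epsilon_G$ and $\epsilon_i$. Let $\omega_L$ be the invariant form on $L^\times$ given by the basis $1,w,\dots,w^{h-1}$.

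On the regular set, $g\mapsto P_g$ is a submersion with fibres $L^\times\backslash(H_i\times H_j)$. By invariance, $\omega_G/dP=J(P)\,\omega_i\omega_j/\omega_L$ for some function $J$. Over $\bar F$, a translation $g\mapsto agb$ identifies the two types and preserves $P$. A basis of $\Mat_h(R_i)$ has determinant $\pm\delta_i^{h^2}$ in the standard basis of $\Mat_h\times\Mat_h$. By \eqref{disc}, the translation thus takes $\omega_1\omega_2$ to $\pm\omega_0\omega_3$, and $|J(P)|$ is independent of the type. We take $d\mu=|J(P)|\,dP/\vol(L^\times/\Gamma)$. The last claim follows from the submersion property.
\end{proof}

For equivariant $\phi$, put $\phi^-(t)=\sum_M\phi(M,\OO^h,t)$.

\begin{prop}\label{chart}
For spherical $f$ and a locally bounded measurable function $\Phi$ on monic polynomials,
$$\frac{\epsilon_G}{\epsilon_0\epsilon_3}\int_G(f\Omega)(g)\Phi(P_g)\,dg=\frac1\epsilon\int_{\Mat_h(F)}(f\chi)^-(t)\,\Phi(P_t)\,dt ,$$
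where the left side is of type $(0,3)$ and $\vol\Mat_h(\OO)=1$.
\end{prop}
\begin{proof}
For $a\in\GL_h(F)$, let $b(t,a)$ be the map $m-\zeta_3y\mapsto am+(t-\zeta_3)y$. These maps form the subgroup of $G$ acting trivially on $V/V^+$. Its right Haar measure is $dt\,da$, where $\vol\GL_h(\OO)=1$. Almost every $g^{-1}$ is uniquely of the form $k\,b(t,a)$ with $k\in H_3$. Since
$$\End_\OO(R_3^h)=\Mat_h(R_3)\oplus\Hom_\OO(R_3^h,\OO^h),$$
we have $\epsilon_G\,dg=\epsilon_3\epsilon\,dk\,dt\,da$. In these coordinates $P_g=P_t$ and
$$(f\Omega)(g)=f\big(\Lambda(a\OO^h,\OO^h,t),k^{-1}R_3^h\big)\,\chi(k^{-1}R_3^h).$$
Integrate over $k$ and $a$, and use $\epsilon_0=\epsilon^2$.
\end{proof}

\section{Parabolic reduction formula}\label{s4}
In this section we reduce Theorem \ref{fl} to irreducible polynomials, and then prove it for $h=1$.

\subsection{The reduction}
\begin{prop}\label{descent}
Let $P=P'P''$ be regular. If Theorem \ref{fl} holds for $P'$ and $P''$ and all spherical functions, then it holds for $P$.
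\end{prop}
\begin{proof}
Take a double structure of either type with invariant $P$. Let $V=V'\oplus V''$ be the corresponding decomposition, of dimensions $2h'$ and $2h''$. Put $\n=\Hom_F(V'',V')$, and let $\n_i$ be the subspace of $K_i$-linear maps. An element of $\n_i\cap\n_j$ commutes with $w$ and so is zero. Hence $\n=\n_i\oplus\n_j$.

Every lattice is $(1+X)(\Lambda'\oplus\Lambda'')$, with unique lattices $\Lambda'\subset V'$, $\Lambda''\subset V''$ and a unique $X\in\n/\Hom(\Lambda'',\Lambda')$. Fix $\Lambda_i',\Lambda_i'',\Lambda_j',\Lambda_j''$. Let $S$ be the part of the orbital integral coming from lattices with these pieces, and put
$$b(X)=f\big(\Lambda_i'\oplus\Lambda_i'',\,(1+X)(\Lambda_j'\oplus\Lambda_j'')\big).$$

We claim that $S=0$ unless all four pieces are free. Over a maximal order this is clear, so we need only consider $j=3$. The function $a(X)=\chi((1+X)(\Lambda_3'\oplus\Lambda_3''))$ is $\n_3$-invariant and compactly supported modulo $\n_3$. The sum $S$ is proportional to
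$$\int_{\n_0}\int_\n a(X)b(X-X_0)\,dX\,dX_0=\int_{\n/\n_3}a\cdot\int_\n b .$$
If $\Lambda_3'$ or $\Lambda_3''$ is not $R_3$-stable, then $a=0$. If one of them is stable but not free, the element of Lemma \ref{bass}(a) changes the sign of $a$ and preserves the measure on $\n/\n_3$. This proves the claim.

Suppose now that the pieces are free, and put $\n_i(\OO)=\Hom_{R_i}(\Lambda_i'',\Lambda_i')$. The $R_i$-stable extensions split, so they are parametrized by $\n_i/\n_i(\OO)$, and likewise for $j$. For $j=3$ they all have genus character $\chi(\Lambda_3')\chi(\Lambda_3'')$. Apart from this sign,
$$S=\frac1{\vol(\n_i(\OO)\oplus\n_j(\OO))}\int_\n b=\frac1J\cdot\frac1\nu\int_\n b,$$
where
$$\nu^2=\vol\Hom_\OO(\Lambda_i'',\Lambda_i')\cdot\vol\Hom_\OO(\Lambda_j'',\Lambda_j'),\qquad J=\nu^{-1}\vol(\n_i(\OO)\oplus\n_j(\OO)).$$
The number $\nu^{-1}\int b$ is the value of the normalized constant term of $f$. This is a spherical function on $\GL(V')\times\GL(V'')$ which does not depend on the type. The factor $J$ does not depend on the free lattices: replacing $\Lambda_i'$ by $k\Lambda_i'$, for example, multiplies both $\nu$ and $\vol\n_i(\OO)$ by $|\det k|^{h''}$. So the orbital integral of $f$ is $J^{-1}$ times that of its constant term.

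It remains to see that $J$ is the same for both types. It may be computed over a finite extension splitting $K_1$ and $K_2$. There, replace each lattice by its span over the maximal order. This leaves $\nu$ unchanged and multiplies $J$ by $|\delta_i\delta_j|^{-h'h''}$, which is independent of the type by \eqref{disc}. The two double structures have now become conjugate pairs of idempotents.
\end{proof}

\subsection{Computation for $h=1$}
\begin{prop}\label{h1}
Theorem \ref{fl} holds for $h=1$.
\end{prop}
\begin{proof}
Let $P=T-t$. By \eqref{swap} we may assume $\sgn P=1$. Put $r=\max(0,-v(t))$ and $k=v(\Delta(t))$. Then either $k=-2r$, or $r=0<k$. Central translates of $f$ have the same orbital integrals. So it suffices to treat the generating series $f(\Lambda,\Lambda')=X^{\mathrm{length}(\Lambda'/\Lambda)}$, supported on $\Lambda\subset\Lambda'$.

A lattice $\Lambda$ is principal over its order $R_\Lambda\subset K_j$. Suppose that $R_\Lambda\subset R_j$, with index $q^{d(\Lambda)}$. Then $R_j\Lambda$ is free and contains $\Lambda$ with the same index. The sum over $\Lambda'\in\LL_j$ is therefore $X^{d(\Lambda)}Z_2$ for $j=2$, and $\chi(R_3\Lambda)X^{d(\Lambda)}Z_3$ for $j=3$. Here, in terms of local $L$-factors in the variable $X$,
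$$Z_2=L(1)L(\eta_{K_2/F}),\qquad Z_3=L(\eta)L(\eta_{K_2/F}).$$
If $R_3$ is not maximal, the second formula says $Z_3=1$. This follows from Lemma \ref{cond}, as the maximal ideal of $R_3$ is stable under the next larger order. If $R_\Lambda\supsetneq R_3$, the sum over $\Lambda'$ is zero by Lemma \ref{bass}(a). So we must show
\begin{equation}\label{AB}
A=\frac{L(1)}{L(\eta)}B,\qquad\text{where}\quad A=\sum_{\substack{\Lambda\in\LL_0/\pi^\ZZ\\R_\Lambda\subset R_3}}\chi(R_3\Lambda)X^{d(\Lambda)},\quad B=\sum_{\Lambda\in\LL_1/\pi^\ZZ}X^{d(\Lambda)}.
\end{equation}

The set $\LL_0/\pi^\ZZ$ consists of the lattices $\Lambda(\pi^m\OO,\OO,t)$, $m\in\ZZ$. By \eqref{mat}, those with $m\le-r$ contribute $X^{-m}$ to $A$. By \eqref{swap}, $m$ and $k-m$ contribute equally. For $0<m<k$, the matrix of $\zeta_3$ is diagonal modulo $\pi$. If $K_1$ or $K_2$ is ramified, it is scalar modulo $\pi$, and the contribution is $0$. Otherwise $k$ is even and the contribution is $(-1)^m$. Hence
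$$A=\frac2{1-X}\quad\text{if $k>0$ and some $K_i$ is ramified},\qquad A=X^r\frac{1+X}{1-X}\quad\text{otherwise}.$$

In the Bruhat--Tits tree, $\LL_i/\pi^\ZZ$ ($i=1,2$) is a vertex if $K_i$ is unramified and an edge if $K_i$ is ramified. The exponent $d(\Lambda)$ in $B$ is the distance from $\Lambda$ to $\LL_2$. For $n\ge0$, the elements $\zeta_1$ and $\pi^n\zeta_2$ generate an order exactly when $\pi^nt\in\OO$. So $\LL_1$ and $\LL_2$ have distance $r$.

Let $K_1$ be unramified. Then $B=X^r$. The first case for $A$ does not occur, since $t-\zeta_3$ would be a uniformizer of the ramified field $K_3$, giving $\sgn P=-1$. So \eqref{AB} holds.

Let $K_1$ be ramified. Then $B=2$ if $\LL_1\subset\LL_2$, and $B=X^r(1+X)$ otherwise. The inclusion means that there is a common lattice, modulo $\pi$ of which $\zeta_2$ preserves the unique eigenline of $\zeta_1$. This is equivalent to $r=0$ and $\pi\mid\det z=-\Delta(t)$, that is, to $k>0$. Again \eqref{AB} holds.
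\end{proof}

Together with \eqref{swap} and the proof of Proposition \ref{descent}, we obtain the following.

\begin{cor}\label{split}
Theorem \ref{fl} holds if $P_\tau$ splits over $F$, and also if $P_\tau$ has a factor of sign $-1$.
\end{cor}

\section{The fundamental lemma}\label{s5}
In this section we prove Theorem \ref{fl}. The main point is that the relative characters of generic unramified representations see only split polynomials.

\subsection{Two local lemmas}
Let $\Pi$ be an irreducible representation of $G$. Let $\ell_i$ be an $H_i$-invariant functional on $\Pi$. Let $\ell_j$ be a functional on the contragredient, which is $H_2$-invariant if $j=2$ and $(H_3,\eta\circ\det)$-equivariant if $j=3$. We call $f\mapsto\ell_i(\Pi(f)\ell_j)$ a \emph{relative character}. Each of these functionals is unique up to a scalar, and $\ell_i\neq0$ forces $\Pi$ to be self-dual \cite{JR,Guo97,BM}. For $\ell_3$, uniqueness follows after twisting by $\eta\circ\det$.

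\begin{lem}\label{relchar}
Let $\Pi$ be unitary, generic and unramified, with trivial central character. Every relative character of $\Pi$ is a Radon measure concentrated on the set of $g$ for which $P_g$ is regular and split.
\end{lem}
\begin{proof}
We may assume that $\Pi$ is self-dual. Its Satake parameters are then stable under inversion and have product $1$. So $\Pi$ is induced from the representation $\bigotimes_a(\mu_a\times\mu_a^{-1})$ of the Levi factor $\mathbf M=\GL_2(F)^h$ of the standard parabolic $\mathbf{P}=\mathbf{MN}$. By \cite[Corollary 2.5]{JS}, $q^{-1/2}<|\mu_a(\pi)|<q^{1/2}$.

The group $K_i^\times/F^\times$ acts simply transitively on a dense open subset of $\mathbb P^1(F)$. Integration over it, against $\eta\circ\det$ for $K_3$, gives a nonzero functional on $\mu_a\times\mu_a^{-1}$. The bound on $\mu_a$ makes this integral absolutely convergent, so the functional is the pairing with an integrable section on $\mathbb P^1(F)$. By Fubini's theorem, the resulting relative character of $\mathbf M$ is a locally integrable function $\Theta$.

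The group $\mathbf P\cap H_i$ is a Borel subgroup of $H_i$, and its modulus character is the restriction of $\delta_{\mathbf P}^{1/2}$. Integrating the functionals above over the closed orbit $(\mathbf P\cap H_i)\backslash H_i$ thus gives a nonzero $\ell_i$, and likewise a nonzero $\ell_j$. By uniqueness, the relative character of $\Pi$ is a multiple of
$$f\longmapsto\int_{\GL_h(\OO_{K_i})\times\GL_h(\OO_{K_j})}\int_{\mathbf M}\int_{\mathbf N}f(k_i^{-1}mnk_j)\,\delta_{\mathbf P}^{1/2}(m)\,\Theta(m)\,dn\,dm\,dk_i\,dk_j ,$$
with a factor $\eta(\det k_3)$ if $j=3$. The invariant polynomial of $k_i^{-1}mnk_j$ is $P_m$. It is split, and it is regular for almost all $m$.
\end{proof}

A function $f$ on $G$ is \emph{cuspidal} if $\int_Uf(xuy)\,du=0$ for all $x,y\in G$ and all unipotent radicals $U\ne1$ of parabolic subgroups. Our definitions also make sense when $K_1$ or $K_2$ is split.

\begin{lem}\label{cusp}
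Suppose that $q$ is odd and $K_1=K_2=F\times F$. Then some cuspidal $f\in C_c^\infty(G)$ has a nonzero regular orbital integral.
\end{lem}
\begin{proof}
After a translation we may use the blocks of \eqref{block}. Let $\psi$ be a character of $F$ which is trivial on $\pi\OO$ but not on $\OO$. Let $x\in\Mat_h(\OO)$ reduce to a generator of $\mathbb F_{q^h}^\times$. Put $f(g)=\psi(\pi^{-1}\tr(C+xB))$ on $1+\pi\Mat_{2h}(\OO)$, and $f=0$ elsewhere. This is the character attached to $\left(\begin{smallmatrix}0&1\\x&0\end{smallmatrix}\right)$, a matrix with no invariant subspace modulo $\pi$. So it is nontrivial on the intersection with every $U$, and $f$ is cuspidal.

By \eqref{block}, $\tr(A^{-1}BE^{-1}C)$ is a function of $P_g$. Consider $\int f(g)\psi(\lambda\tr(A^{-1}BE^{-1}C))\,dg$ for large $|\lambda|$. The integration over $C$ restricts $B$ to a nonempty open subset of $\pi^2\Mat_h(\OO)$, on which the remaining integrand is $1$. The integral is thus positive, and the regular orbital integrals cannot all vanish.
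\end{proof}

\subsection{Global data}
Choose a totally imaginary number field $\mathbf F$ with a place $v_0$ such that $\mathbf F_{v_0}=F$. Choose quadratic extensions $\mathbf K_1,\mathbf K_2$ with completions $K_1,K_2$ at $v_0$, and further finite places $v_1,v_2,v_3$, such that:
\begin{itemize}
\item $v_1$ and $v_3$ split in both fields, and $v_1$ is odd;
\item $v_2$ ramifies in $\mathbf K_1$ and splits in $\mathbf K_2$.
\end{itemize}
A change of the generators $\zeta_1,\zeta_2$ transforms $w$ by the same affine map for both types. So we may take global generators which generate $R_1,R_2$ at $v_0$. Then $\iota_i$, $H_i$, $P_g$ and $\eta$ are defined globally, and $\prod_v\Omega_v(g)=1$ for rational regular $g$.

In this section we divide by $L_v^\times$ instead of $\Gamma$, with the same measure for both types. We say that $f_v$ and $f_v'$ \emph{match} if $O_{12}(P,f_v)=O_{03}(P,f_v')$ for all regular $P$. We have three sources of matching pairs.
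\begin{enumerate}
\item If $\mathbf K_1$ or $\mathbf K_2$ splits at $v$, the two types agree up to order and $\Omega_v=1$. Then every $f_v$ matches a multiple of a translate of $f_v$ or of $f_v^\vee$. At almost all $v$ split in $\mathbf K_1$, every spherical function matches itself.
\item At almost all $v$, the unit functions match. Outside case (1) this is Guo's fundamental lemma \cite{Guo96}, in the form recalled in \cite[\S2]{LM}, together with Corollary \ref{split}.
\item At a finite place, every $f_v\in C_c^\infty$ with regular support has a match, because $g\mapsto P_g$ is a submersion on the regular set.
\end{enumerate}

\subsection{Proof of Theorem \ref{fl}}
Suppose that the theorem fails for a spherical $f$. By Corollary \ref{split} and Proposition \ref{weyl}, it fails at $P_g$ for all $g$ in a nonempty open set of regular elements of type $(1,2)$. Let $f_{v_1}$ be as in Lemma \ref{cusp}. By weak approximation, there is a $g_0\in\GL_{2h}(\mathbf F)$ in this open set such that $P_0=P_{g_0}$ is irreducible at $v_3$ and $O_{12}(P_0,f_{v_1})\ne0$.

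At each $v\ne v_0,v_1$ choose $f_v\ge0$ with $f_v(g_0)>0$ and with a match $f_v'$. We take unit functions at almost all places and a spherical function at $v_2$. At $v_1$ and $v_2$ we use the matches from (1). Only finitely many rational polynomials occur on the support of $f\otimes\bigotimes_{v\ne v_0}f_v$. We take the support of $f_{v_3}$ so small that $P_0$ is the only one, and that all invariant polynomials on this support are regular and irreducible.

Let $\varphi\in C_c^\infty(G)$. Form the automorphic kernel of $\varphi\otimes\bigotimes f_v$ with trivial central character, and integrate it over the automorphic quotients of $H_1$ and $H_2$ modulo the centre. Because of the conditions at $v_1$ and $v_3$, we obtain an absolutely convergent identity, as in \cite{FMW}:
\begin{equation}\label{rtf}
\sum_P\vol(L^\times\mathbb A^\times\backslash\mathbb A_L^\times)\,O_{12}(P,\varphi)\prod_{v\ne v_0}O_{12}(P,f_v)=\sum_\Pi J_\Pi(\varphi).
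\end{equation}
Here $P$ runs over the irreducible regular polynomials over $\mathbf F$, with $L=\mathbf F[T]/(P)$, and $\Pi$ runs over cuspidal representations. We have used that a $P$ which occurs at every place occurs over $\mathbf F$, by the Hasse principle for quaternion algebras over $L$. The groups $H_0$ and $H_3$, the character $\eta\circ\det$ on $H_3$ and the functions $f_v'$ give the same formula with $O_{03}$ and distributions $J'_\Pi$. By uniqueness of the local functionals, $J_\Pi$ and $J_\Pi'$ are relative characters of $\Pi_{v_0}$.

Suppose that $\varphi$ matches itself. Then the two spectral sides agree. They still agree if we insert arbitrary spherical functions at the places split in $\mathbf K_1$, outside a fixed finite set. By linear independence of characters, we may fix the components of $\Pi$ at these places. By Ramakrishnan's theorem \cite{Ra}, used as in \cite{FMW}, these components determine $\Pi$ up to a twist by $\eta$. Only representations unramified at $v_2$ contribute, and $\eta$ is ramified there. Hence
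$$J_\Pi(\varphi)=J'_\Pi(\varphi)\qquad\text{for every }\Pi .$$

Exhaust the regular split polynomials over $F$ by increasing compact open sets $U_n$. By Corollary \ref{split}, the truncations $f(g)\one_{U_n}(P_g)$, formed for the two types, match each other. The argument just given applies verbatim to this matching pair. If $\Pi_{v_0}$ is unramified, Lemma \ref{relchar} lets us pass to the limit, and $J_\Pi(f)=J'_\Pi(f)$. If $\Pi_{v_0}$ is ramified, both sides are zero.

So the geometric sides of the two formulas agree for $\varphi=f$. Away from $v_0$ their factors are equal. If polynomials other than $P_0$ contribute to the second formula, they are finite in number, and a smaller support at $v_3$ removes them. Thus only $P_0$ remains, and its factor away from $v_0$ is nonzero. We conclude that $O_{12}(P_0,f)=O_{03}(P_0,f)$, a contradiction. \qed

\section{Computation of the intersection number}\label{s6}
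In this section we prove \eqref{main} for almost all $P_\gamma$. Let $\CC$ be the space of equivariant functions supported on finitely many $H_3$-orbits. It contains $f\chi$. Define
$$(\mathsf L_s\phi)(\Lambda)=\sum_{\Lambda'\supset\Lambda}[\Lambda':\Lambda]^{-h-s}\phi(\Lambda'),\qquad
(\mathsf L_s^\vee\phi)(\Lambda)=\sum_{\Lambda'\subset\Lambda}[\Lambda:\Lambda']^{-h-s}\phi(\Lambda').$$
By Lemma \ref{bass}(b), these operators agree on $\phi$ and on $|\phi|$. Let $T_a$ be the operator which sums over all $\Lambda'\supset\Lambda$ with $\Lambda'/\Lambda\cong\mathbb F_q^a$. By Tamagawa's identity \cite{Ta}, the inverse of $\mathsf L_s$ is the finite Hecke operator
\begin{equation}\label{tam}
\mathsf L_s^{-1}=\sum_{a=0}^{2h}(-1)^aq^{a(a-1)/2-a(h+s)}T_a .
\end{equation}
We write $Z(s)=\sum_{M\subset\OO^h}[\OO^h:M]^{-h-s}$. It converges for $s>-1$, and equals the same sum over $M\supset\OO^h$.

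\subsection{Convergence}
We call an irreducible regular polynomial $P_t$ \emph{good} if
$$\sum_{\pi^\ZZ\backslash\{(M,N)\}}(\mathsf L^\vee_{-1/2}|\phi|)(M,N,t)<\infty\qquad\text{for all }\phi\in\CC .$$

\begin{lem}\label{good}
For $\phi\in\CC$, the function $\mathsf L^\vee_{-1/2}|\phi|$ is finite. Almost every irreducible regular polynomial is good.
\end{lem}
\begin{proof}
The function $|\phi|$ is bounded by a Hecke translate of $|\chi|$. So $\mathsf L_{-1/2}^\vee|\phi|$ is bounded by a multiple of $f_r|\chi|$ for some $r$, where $f_r=|\det|^{h-1/2}\one_{\pi^{-r}\Mat_{2h}(\OO)}$. Each value of $f_r|\chi|$ is a zeta integral on $\GL_h(K_3)$. It converges because $h-\frac12>h-1$.

By Proposition \ref{weyl}, it now suffices to show that $\int f_r(g)\one_U(P_g)\,dg<\infty$ for every bounded set $U$. Let $\|Q_g\|$ be the largest absolute value of a coefficient of $Q_g=\det(g)P_g$. If $P_g\in U$, then $\|Q_g\|\ll|\det g|$. Since $dg$ is a multiple of $|\det g|^{-2h}$ times the additive measure, we need $\|Q_g\|^{-h-1/2}$ to be locally integrable on $\Mat_{2h}(F)$. By resolution of singularities, this holds if the ideal of coefficients of $Q_g$ has log canonical threshold at least $h+1$.

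This can be checked over $\bar F$, and at the origin, since the ideal is homogeneous. By \eqref{block} the ideal is $(Q_0,\dots,Q_h)$, where $Q_m$ is the sum of the terms of $\det g$ with exactly $m$ factors from the block $C$. Give the entry $g_{ab}$ the weight $\langle b-a\rangle^2$, where $\langle\cdot\rangle\in[0,2h)$ is the residue modulo $2h$. A permutation $\sigma$ occurring in $Q_m$ satisfies
$$\sum_a\langle\sigma a-a\rangle=2h\cdot\#\{a:\sigma a<a\}\ge2hm .$$
Its weight is therefore at least $2hm^2$, with equality only for the cyclic shift by $m$. So the lowest terms of $Q_0,\dots,Q_h$ are squarefree monomials in disjoint sets of variables. They generate an ideal of threshold $h+1$. Semicontinuity of the threshold \cite[\S9.5.D]{La} finishes the proof.
\end{proof}

\subsection{A vanishing lemma}
The vanishing of $\Orb_\tau(f,0)$ persists when one of the two lattices is held fixed.

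\begin{lem}\label{vanish}
Let $\phi\in\CC$ and $\psi=\mathsf L_0\phi$, and let $P_t$ be good of sign $-1$. For every lattice $N_0$,
$$\sum_M\psi(M,N_0,t)=\sum_N\psi(N_0,N,t)=0 .$$
In particular this holds for every $\psi\in\CC$.
\end{lem}
\begin{proof}
By \eqref{swap} the two sums are negatives of each other. We show that they are also equal. Expand the first using $\psi=\mathsf L_0\phi$ and the second using $\psi=\mathsf L_0^\vee\phi$. Both expansions converge absolutely. Fix $\Lambda'=\Lambda(M',N',t')$ and collect the terms from its $\GL_h(F)$-orbit. Write these lattices as $x^{-1}\Lambda'$ in the first sum and as $y\Lambda'$ in the second. By \eqref{incl}, the two contributions are $Z(0)\phi(\Lambda')/(\epsilon\vol\mathrm{Stab}\,\Lambda')$ times the following probabilities:
\begin{align*}
&\text{that $xt-t'x\in\Hom(N_0,M')$, for uniform $x\in\Hom(N_0,N')$;}\\
&\text{that $ty-yt'\in\Hom(N',N_0)$, for uniform $y\in\Hom(M',N_0)$.}
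\end{align*}
Let $\mathbf e$ be an additive character of conductor $\OO$. Both probabilities equal the average over $x$ and $y$ of
$\mathbf e(\tr y(xt-t'x))=\mathbf e(\tr(ty-yt')x)$.
The last assertion follows from \eqref{tam}.
\end{proof}

\subsection{The intersection number as a lattice count}
Fix a good polynomial $P=P_u$ of sign $-1$. For an equivariant function $\phi$ and $0<s\le1/(4h)$, put
$$I(\phi,s)=\sum_{M,N}(\vol N)^{-s}\avg_{t\in u+\Hom(N,\OO^h)}\phi(M,N,t),$$
where the sum is over all pairs of lattices. We will compute the limit of $I(f\chi,s)$ as $s\to0$ in two ways.

\begin{lem}\label{key}
For $\phi\in\CC$ we have, with absolute convergence,
$$I(\mathsf L_s\phi,s)=\sum_{M\supset\OO^h}\sum_N(\vol N)^{-s}(\mathsf L_0^\vee\phi)(M,N,u).$$
\end{lem}
\begin{proof}
We compare the coefficients of $\phi(\Lambda')$, for $\Lambda'=\Lambda(M',N',t')$. Put
$$M_1=M'+\OO^h,\qquad M_2=M_1+(u-t')N'.$$
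By \eqref{incl}, the coefficient on the left is
$$(\vol N')^{-s}\sum_{M\subset M'}[M':M]^{-h-s}\sum_{N\subset N'}[N':N]^{-h}\,p(N),$$
where $p(N)$ is the probability that $(t-t')N\subset M'$ for $t\in u+\Hom(N,\OO^h)$. We have $p(N)=[M_1:M']^{-h}$ if $(u-t')N\subset M_1$, and $p(N)=0$ otherwise. This condition confines $N$ to a sublattice of $N'$ of index $[M_2:M_1]$. So the coefficient is
$$(\vol N')^{-s}\,Z(s)\,Z(0)\,[M_2:M']^{-h}.$$
On the right the coefficient is
$$\sum_{M\supset M_2}[M:M']^{-h}\sum_{N\supset N'}[N:N']^{-h}(\vol N)^{-s},$$
which is the same number.

The coefficients are positive, so it remains to bound the right side for $|\phi|$. Suppose that $\Lambda(M,N,u)$ contains a lattice in the support of $\phi$ with index $q^m$. Then it is stable under $\pi^{m+r}\zeta_3$, where $r$ depends only on $\phi$. By \eqref{bound}, $\rho=\vol M/\vol N$ satisfies $|\log_q\rho|\le hm+O(1)$. Hence, uniformly in $s$,
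\begin{equation}\label{dom}
\rho^s\ll q^{m/2},\qquad |\rho^s-1|/s\ll q^{m/2}.
\end{equation}
Let $\sum'$ denote the sum over those $M\supset\OO^h$ with $\pi M\not\supset\OO^h$. These $M$ represent the lattices modulo $\pi^\ZZ$. For a homothety invariant function $\psi$,
\begin{equation}\label{geom}
\sum_{M\supset\OO^h}\sum_N(\vol N)^{-s}\psi(M,N,u)=\frac1{1-q^{-hs}}{\sum_M}'(\vol M)^{-s}\sum_N\rho^s\,\psi(M,N,u).
\end{equation}
For $\psi=\mathsf L_0^\vee|\phi|$ this is finite by \eqref{dom}, because $\vol M\ge1$ and $P$ is good.
\end{proof}

\begin{prop}\label{lim1}
We have $\displaystyle\lim_{s\to0}I(f\chi,s)=\frac1{h\ln q}\left.\frac d{ds}\right|_{s=0}\Orb_{\tau_u}(f,s)$.
\end{prop}
\begin{proof}
By \eqref{tam} we can write $f\chi=\sum_{a=0}^{2h}q^{-as}\mathsf L_s\phi_a$, with $\phi_a\in\CC$ independent of $s$. Put $\psi_a=\mathsf L_0\phi_a=\mathsf L_0^\vee\phi_a$, so that $\sum_a\psi_a=f\chi$. Apply Lemma \ref{key} and \eqref{geom}. By Lemma \ref{vanish} we may replace $\rho^s$ by $\rho^s-1$, and we obtain
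$$I(f\chi,s)=\sum_aq^{-as}{\sum_M}'(\vol M)^{-s}\sum_N\frac{\rho^s-1}{1-q^{-hs}}\,\psi_a(M,N,u).$$
By \eqref{dom} and dominated convergence, the limit is
$$\frac1{h\ln q}{\sum_M}'\sum_N(f\chi)(M,N,u)\ln\rho .$$
Compare this with \eqref{orbt}.
\end{proof}

\begin{prop}\label{lim2}
We have $\displaystyle\lim_{s\to0}I(f\chi,s)=\Int(P,f)$.
\end{prop}
\begin{proof}
Put $\phi=f\chi$. The sum $I(\phi,s)$ converges absolutely, by Lemma \ref{key} and the previous proof. Write $N=x\OO^h$, so that the sum over $N$ becomes $\epsilon^{-1}\int|\det x|^{-h}dx$. Then move $\Lambda(M,N,t)$ by $x^{-1}$. Since $\vol\Hom(N,\OO^h)=|\det x|^{-h}$, we find
$$I(\phi,s)=\frac1\epsilon\int\phi^-(t)\int_{X_t}|\det x|^{-s}\,dx\,dt,\qquad X_t=\{x:ux-xt\in\Mat_h(\OO)\}.$$

Let $U$ be an open neighbourhood of $P$ consisting of irreducible regular polynomials of sign $-1$. By Lemmas \ref{good} and \ref{vanish}, $\phi^-(t)=0$ for almost all $t$ with $P_t\in U$. By \eqref{bound}, $\phi^-$ has bounded support. So we may integrate over a compact set on which $P_t\notin U$. There $P_t$ is prime to $P$, and the map $x\mapsto ux-xt$ has determinant $\pm\Res(P,P_t)\ne0$. Hence $X_t$ runs through finitely many lattices, and $\vol X_t=|\Res(P,P_t)|^{-1}$. It follows that
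$$\lim_{s\to0}I(\phi,s)=\frac1\epsilon\int\phi^-(t)\Phi(P_t)\,dt,$$
where $\Phi(P')=|\Res(P,P')|^{-1}$ outside $U$ and $\Phi=0$ on $U$. By Proposition \ref{chart}, Proposition \ref{weyl} and Theorem \ref{fl}, this equals the integral
$$\frac{\epsilon_G}{\epsilon_1\epsilon_2}\int_Gf(g)\Phi(P_g)\,dg$$
of type $(1,2)$. No $P_g$ of that type lies in $U$, so this is $\Int(P,f)$.
\end{proof}

\section{Proof of the main theorem}\label{s7}
Propositions \ref{lim1} and \ref{lim2} prove \eqref{main} for good $P_\gamma$ in characteristic $0$. In this section we show that both sides depend only on the data modulo a power of $\pi$. This is an elementary instance of the method of close local fields \cite{Ka}.

\begin{lem}\label{close}
Let $F$ have any characteristic, and let $P\in\OO[T]$ be irreducible and regular of sign $-1$. Given $f$, there is an $n$ with the following property. Let $F'$ be a local field with an isomorphism $\OO'/\pi'^n\cong\OO/\pi^n$ sending $\pi'$ to $\pi$. Take any monic lifts to $\OO'$ of $P$ and of the minimal polynomials of $\zeta_1,\zeta_2$, and transfer $f$ by elementary divisors. Then the new data satisfy the same hypotheses, and each side of \eqref{main} is unchanged.
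\end{lem}
\begin{proof}
The condition that $\OO[\zeta_i]$ is a discrete valuation ring can be read modulo $\pi^2$. Separability and regularity are preserved for large $n$. The value $\eta(x)$ for $x\in\OO$ depends only on whether $x$ is a norm from $R_1$ modulo $\pi x\delta_1^2$. So it is preserved when $v(x)$ is bounded and $n$ is large. In particular the sign of $P$ is preserved.

Let $t$ be the companion matrix of $P$. By irreducibility and compactness, the valuation of $\det(x,tx,\dots,t^{h-1}x)$ is bounded on primitive vectors $x\in\OO^h$. The same bound holds over $F'$, so the lift of $P$ is irreducible.

In \eqref{orbt}, normalize $M$ by $M\subset\OO^h$ and $M\not\subset\pi\OO^h$. The inclusions \eqref{bound} hold with $r$ depending only on $f$. Together with the bound above, they confine $M$, $N$ and $\Lambda_3$ between $\pi^{\pm n_1}$ times the standard lattices, with the same $n_1$ over both fields. For $n$ large compared with $n_1$, such lattices correspond bijectively. The bijection preserves volumes, relative positions, freeness and $\chi$. So the orbital integrals agree.

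For \eqref{int}, we may assume after a central translation that $f$ is supported in $\Mat_{2h}(\OO)$. The polynomial $P_g$ is the characteristic polynomial of $w$ over $K_1$. Therefore $\det(g)^{h^2}\Res(P,P_g)$ is a universal integral polynomial in $g$ and in the coefficients of the data. It never vanishes on $G$, since $P$ is irreducible and $P_g\neq P$. So its valuation is bounded on the support of $f$. For large $n$, \eqref{int} is then a finite sum over $\Mat_{2h}(\OO/\pi^n)$, and this sum is the same over both fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{afl}]
The vanishing at $s=0$ was proved in Section \ref{s2}. Take $n$ as in Lemma \ref{close} for $P=P_\gamma$. If $F$ has characteristic $0$, let $F'=F$. Otherwise let $F'$ be a $p$-adic field with residue field $\mathbb F_q$ and absolute ramification index at least $n$. The lifts of $P$ to $\OO'$ form an open set, so one of them is good by Lemma \ref{good}. For this lift, \eqref{main} holds by Propositions \ref{lim1} and \ref{lim2}. By Lemma \ref{close} it holds for $P_\gamma$.
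\end{proof}

\begin{thebibliography}{Guo97}
\bibitem[Ba]{Ba} H. Bass, \emph{On the ubiquity of Gorenstein rings}, Math. Z. 82 (1963).
\bibitem[BM]{BM} P. Broussous and N. Matringe, \emph{Multiplicity one for pairs of Prasad--Takloo-Bighash type}, Int. Math. Res. Not. (2021).
\bibitem[Cl]{Cl} L. Clozel, \emph{The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).
\bibitem[FMW]{FMW} B. Feigon, K. Martin and D. Whitehouse, \emph{Periods and nonvanishing of central $L$-values for $\GL(2n)$}, Israel J. Math. 225 (2018).
\bibitem[GKZ]{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series. II}, Math. Ann. 278 (1987).
\bibitem[Guo96]{Guo96} J. Guo, \emph{On a generalization of a result of Waldspurger}, Canad. J. Math. 48 (1996).
\bibitem[Guo97]{Guo97} J. Guo, \emph{Uniqueness of generalized Waldspurger model for $\GL(2n)$}, Pacific J. Math. 180 (1997).
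\bibitem[HL]{HL} B. Howard and Q. Li, \emph{Intersections in Lubin--Tate space and biquadratic fundamental lemmas}, arXiv:2010.07365.
\bibitem[JR]{JR} H. Jacquet and S. Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[Ka]{Ka} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem[Li19]{Li19} Q. Li, \emph{A computational proof of the linear Arithmetic Fundamental Lemma of $\GL_4$}, arXiv:1907.00090.
\bibitem[Li22]{Li22} Q. Li, \emph{An intersection formula for CM cycles on Lubin--Tate spaces}, Duke Math. J. 171 (2022); arXiv:1803.07553.
\bibitem[Li25]{Li25} Q. Li, \emph{A proof of the biquadratic linear AFL for $\GL(4)$}, arXiv:2505.22625.
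\bibitem[LM]{LM} Q. Li and A. Mihatsch, \emph{On the linear AFL: the non-basic case}, arXiv:2208.10144.
\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{A mild Tchebotarev theorem for $\GL(n)$}, J. Number Theory 146 (2015).
\bibitem[Ta]{Ta} T. Tamagawa, \emph{On the $\zeta$-functions of a division algebra}, Ann. of Math. 77 (1963).
\end{thebibliography}
\end{document}
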